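\documentclass[oneside,leqno,12pt]{article}
\usepackage{amssymb,amsmath}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{corollary}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newenvironment{proof}{\noindent\textbf{Proof.}}{\hfill $\Box$\medskip}

\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Ad}{Ad}

\title{Characters of direct limits of compact semisimple Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the indecomposable characters of an arbitrary direct limit of
compact simple Lie groups, and prove a product formula for those of an
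arbitrary direct limit of compact semisimple Lie groups. Earlier
classifications required the embeddings to be diagonal.

Key words (2020 MSC): 22E66, 22D25, and 17B65.
\end{abstract}

\section*{Introduction}

The study of characters, or equivalently of finite factor representations, of
direct limits of compact groups was begun by \c{S}.~Str\u{a}til\u{a} and
D.~Voiculescu fifty years ago, \cite{SV}, \cite{V}. The indecomposable
characters of $U(\infty)$, $SO(\infty)$, and $Sp(\infty)$ are known, see
\cite{V}, \cite{VK}, \cite{B1}, \cite{B2}, \cite{OO1}, and \cite{OO2}.
T.~Enomoto and M.~Izumi, \cite{EI}, found the characters of the unitary groups
of a large class of AF algebras, including all simple unital ones; see also the
recent paper \cite{NN}. In all these cases the embeddings are \emph{diagonal}:
a natural module of each group restricts to a sum of natural and trivial
modules of the preceding one. For other embeddings the problem has to our
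knowledge remained open, even for chains of simple groups. Two analogous
problems have been solved without such a restriction. S.~Thomas, \cite{T},
treated the characters of direct limits of finite alternating groups, and
I.~Penkov and A.~Petukhov, \cite{PP}, determined which locally simple Lie
algebras have non--trivial ideals in their enveloping algebras.

In this paper the embeddings are arbitrary. Let $G=\varinjlim G_n$ with $G_n$
compact and simple, let $V_n$ be the natural module of $G_n$, and let $s_n$ be
the codimension of the $G_1$--invariants in $V_n$. Unless $G$ is compact or is
one of the three classical direct limits, Theorem \ref{simple} shows that
there are exactly three possibilities:
\begin{itemize}
\item the only character of $G$ is the trivial one;
\item the indecomposable characters are $\tau^p\bar\tau^q$ for integers
$p,q\geq0$, where $\tau(g)=\lim \Tr_{V_n}(g)/\dim V_n$;
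\item the indecomposable characters are $\exp(-a\psi-b\bar\psi)$ for real
$a,b\geq0$, where $\psi(g)=\lim \Tr_{V_n}(1-g)/s_n$.
\end{itemize}
The restrictions of the $V_n$ to $G_1$ determine which case occurs. Proper
irreducible embeddings always lead to the first case, while some other
non--diagonal embeddings lead to a continuum of characters.

For semisimple $G_n$, Theorem \ref{main} characterizes the indecomposable
characters as products. Each factor either comes from a compact or classical
simple quotient of $G$, or is a limit built from traces in natural modules. In
this generality the latter factors are described by asymptotic conditions and
are not listed, as they account for the extreme traces of arbitrary AF
algebras. We do not claim that the factorization is unique.

Our method comes from the work of I.~Dimitrov and I.~Penkov, \cite{DP}. They
label the Bratteli diagram of a chain of semisimple Lie algebras by Dynkin
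indices, and show that bounded indices force the diagram to split into strings
of standard embeddings. We show that a character also bounds indices. If
irreducible characters converge, then the index per unit of dimension,
multiplied by $s_n$, stays bounded. So either the argument of \cite{DP}
applies, or the index per unit of dimension tends to zero. In the second case
the characters are close to monomials in natural traces.

Some other ideas are borrowed as well. Comparing fourth and second moments to
exploit convergence is a device of A.~Okounkov and G.~Olshanski, \cite{OO1}.
Approximations by monomials appear in \cite{EI} and \cite{T}, and for exterior
powers in \cite{Bo}. Proposition \ref{khinchin} follows Khinchin's
factorization of probability laws, cf.\ \cite{K}, and Proposition
\ref{additive} is modelled on the ergodicity criterion for Poisson suspensions.

\section{General preliminaries}

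We fix a chain $G_1\to G_2\to\dots$ of compact, connected, simply connected
Lie groups, whose homomorphisms have finite kernels. Its direct limit is $G$,
and $\fg=\bigcup\fg_n$ is the union of the Lie algebras. Passing to universal
covers reduces any chain of compact connected semisimple groups to this
situation. By a \emph{quotient} of $G$ we mean the limit of the chain obtained
by deleting all simple factors which lie in a given ideal of $\fg$. We call
$SU(\infty)$, $Spin(\infty)$, and $Sp(\infty)$ the \emph{finitary} groups.

A \emph{character} is a central positive definite function $\chi$ with
$\chi(1)=1$ which is continuous on each $G_n$. It is \emph{indecomposable} if
it is an extreme point of the set of characters. We write $\tr$ for the
normalized trace, and $\chi_\lambda$ for the normalized character of an
irreducible module $\lambda$. A character of $G_n$ is a countable convex
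combination of the $\chi_\lambda$. For functions $f_n$ on $G_n$, the notation
$f_n\to f$ means uniform convergence on each $G_m$. As $G_m$ is connected and
perfect, a character of modulus $1$ near the identity is trivial on $G_m$.

We use three standard facts, see \cite{V}, \cite{VK}, and \cite[\S\S 9, 10]{O}.
\begin{itemize}
\item[(F1)] Each character of $G$ is the barycenter of a probability measure
on the indecomposable characters.
\item[(F2)] If $\chi$ is indecomposable, there is a random sequence of
irreducible $G_n$--modules $\lambda_n$ such that
$\E\chi_{\lambda_n}=\chi|_{G_n}$ and $\chi_{\lambda_n}\to\chi$ almost surely.
\item[(F3)] A character $\chi$ is indecomposable if and only if
$\int_{G_n}\chi(guhu^{-1})\,du\to\chi(g)\chi(h)$ for all $g,h\in G$.
\end{itemize}
Here (F2) comes from the reverse martingale theorem, and (F3) follows from
(F1), (F2), and the identity
$\int\chi_\lambda(guhu^{-1})\,du=\chi_\lambda(g)\chi_\lambda(h)$.

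We call $\chi$ \emph{mixing} if
$\int_{G_n}|\chi(guhu^{-1})-\chi(g)\chi(h)|\,du\to0$ for all $g,h$. Mixing
characters are indecomposable, and finite products of them are mixing. For a
compact simple group $K$ we have
\begin{equation}\label{variance}
\int_K|\chi_\lambda(guhu^{-1})-\chi_\lambda(g)\chi_\lambda(h)|^2\,du
\leq 1/\rk K.
\end{equation}
Indeed, the difference is a matrix coefficient of the $K$--module of traceless
operators, taken at two vectors of norm at most $1$. All constituents of this
module have dimension greater than $\rk K$, so Schur orthogonality gives
(\ref{variance}).

Let $\cN(G_n)$ be the cone of functions
$f=\sum_{\lambda\neq1}a_\lambda(1-\chi_\lambda)$ with $a_\lambda\geq0$ and
$\sum a_\lambda<\infty$. Let $\cN(G)$ consist of the functions whose
restriction to each $G_n$ lies in $\cN(G_n)$. If $\psi\in\cN(G)$, then
$e^{-\psi}$ is a character. Put
\[
\|f\|_m:=\int_{G_m}f(g)\,dg,\qquad w_m(\lambda):=\|1-\chi_\lambda\|_m .
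\]
Thus $w_m(\lambda)$ is the codimension of the $G_m$--invariants in $\lambda$,
divided by $\dim\lambda$. Counting fixed vectors we get, for $f\in\cN(G_n)$,
$g,h\in G_m$, and $u\in G_n$,
\begin{equation}\label{rank}
|f(g)|\leq2\|f\|_m,\qquad |f(guhu^{-1})|\leq4\|f\|_m .
\end{equation}

An indecomposable character other than $1$ is \emph{prime} if it is not a
product of two non--trivial characters.

\begin{lemma}\label{array}
For infinitely many $n$, let $(\sigma_{n,j})_j$ be a finite family of
characters of $G_n$. Assume that $\prod_j\sigma_{n,j}\to\chi$, and put
$f_n:=\sum_j(1-\sigma_{n,j})$.
\begin{itemize}
\item[\rm(i)] Any sequence of subsums of the $f_n$ has a subsequence converging
to an element of $\cN(G)$. In particular, $\|f_n\|_m$ is bounded for each $m$.
\item[\rm(ii)] After passing to a subsequence, reordering the families, and
appending trivial characters, we have $\sigma_{n,j}\to\sigma_j$ for each $j$.
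Moreover, $\sum_j\|1-\sigma_j\|_m<\infty$ for each $m$, and
$\chi=e^{-\psi}\prod_j\sigma_j$ with $\psi\in\cN(G)$.
\item[\rm(iii)] If $\chi$ is prime, then along a subsequence one member of each
family converges to $\chi$, and the product of the others converges to $1$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Fix $m$, and let $\gamma(t)$ be the one--parameter subgroup of a coroot of
$G_m$. All characters are real on $\gamma$, since $\gamma(t)$ is conjugate to
its inverse. The products are equicontinuous, so they all exceed $1/2$ on a
fixed interval around $t=0$. There each factor is positive by continuity, and
$f_n\leq-\log\prod_j\sigma_{n,j}$. Hence $f_n(\gamma(t))\to0$ as $t\to0$,
uniformly in $n$.

For $f\in\cN(G_m)$ the function $(\mathrm{Re}f)^{1/2}$ is central and
subadditive. The tangent vectors to the conjugates of the subgroups $\gamma$
span $\fg_m$. Therefore the $\mathrm{Re}f_n$ are equicontinuous at $1$, and
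uniformly bounded on the compact connected group $G_m$. The same holds for
subsums $f$, whose real parts are smaller. The functions $\|f\|_m-f$ are
positive definite on $G_m$, so they are equicontinuous everywhere. The
Arzel\`a--Ascoli theorem and a diagonal argument give (i).

(ii) Let $C_m:=1+\sup_n\|f_n\|_m$. Order the $n$th family by decreasing values
of $\sum_{m\leq n}2^{-m}C_m^{-1}\|1-\sigma_{n,j}\|_m$. Then
$\|1-\sigma_{n,j}\|_m\leq2^mC_m/j$. By (i) we may assume that
$\sigma_{n,j}\to\sigma_j$ for all $j$, and then
$\sum_j\|1-\sigma_j\|_m\leq C_m$. Let $J_n\to\infty$ so slowly that
$\sum_{j\leq J_n}|\sigma_{n,j}-\sigma_j|\to0$. By (i) we may also assume that
$\sum_{j>J_n}(1-\sigma_{n,j})\to\psi$. Since $|z-e^{z-1}|\leq|1-z|^2$ for
$|z|\leq1$, we get $\prod_{j>J_n}\sigma_{n,j}\to e^{-\psi}$.

(iii) Here $\psi=0$, as otherwise $e^{-\psi/2}$ could be split off. Likewise
exactly one $\sigma_j$ is non--trivial.
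\end{proof}

\section{The index and the distribution of weights}

Let $K$ be compact, simple, and simply connected. Normalize the invariant form
on $i\fk$ so that the coroots of long roots have squared length $2$. The
\emph{index} $I(W)$ of a module $W$ is defined by
$\Tr_W(Y^2)=I(W)\langle Y,Y\rangle$. The index of a homomorphism of simple
groups is the factor by which it scales the forms. Both are non--negative
integers. We identify an irreducible module with its highest weight $\lambda$,
and set
\begin{equation}\label{dynkin}
\varepsilon(\lambda):=\frac{I(\lambda)}{\dim\lambda}
=\frac{\langle\lambda,\lambda+2\rho\rangle}{\dim K}.
\end{equation}
The second equality is Dynkin's formula, \cite{Dy}.

Let $V(K)$ be a non--trivial $K$--module of least dimension. If $\rk K\geq9$,
then $K$ is classical and we use the usual coordinates $e_i$ for weights. In
this case we call $V(K)$ and its dual \emph{natural modules}, and write
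$\tau_V$ for the normalized character of a natural module $V$. The natural
modules of $G_n$ are those of its simple factors of rank at least $9$.

Here is the result of \cite{DP} in the form we need.

\begin{theo}[{\cite[Theorem 3.1, Corollaries 2.4 and 3.2]{DP}}]\label{DP}
Assume that there are finite--dimensional faithful $\fg_n$--modules $W_n$ such
that $W_{n+1}$ restricts to the sum of $W_n$ and a trivial module. Then $G$ is
a restricted direct product of compact simple groups and finitary groups. If
$G$ is finitary, then $\fg$ is the union of nested simple ideals of the
$\fg_n$, for large $n$.
\end{theo}

The reason is the following. The indices $\alpha(v)$ of $W_n$ on the simple
factors $v$ of $G_n$ satisfy $\alpha(v)=\sum_{v'}\beta(v,v')\alpha(v')$, where
$\beta(v,v')$ is the index of the map from $v$ to the factor $v'$ of
$G_{n+1}$. As the $\alpha(v)$ are positive integers, the descendants of any
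factor eventually form disjoint strings of embeddings of index $1$. The limit
of such a string is compact or finitary.

We now derive a bound on indices from the convergence of characters. A
\emph{random weight} $\mu$ of a module is chosen with probability proportional
to its multiplicity. For the coroot $H$ of a long root,
$\E\mu(H)^2=2\varepsilon(\lambda)$. Below, $c$ and $C$ are positive constants
which may change from line to line and depend only on their subscripts.

\begin{lemma}\label{moments}
Let $\mu$ be a random weight of an irreducible $K$--module $\lambda$, and put
$\varepsilon:=\varepsilon(\lambda)$. Let $H$ and $H'$ be coroots of long roots.
\begin{itemize}
\item[\rm(i)] If $\rk K\geq9$ and the two roots involve disjoint sets of
coordinates, then $\E\,\mu(H)^2\mu(H')^2\leq8\varepsilon^2$.
\item[\rm(ii)] $\E\,\mu(H)^4\leq C(\varepsilon+\varepsilon^2)$.
\end{itemize}
\end{lemma}

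\begin{proof}
(i) By deleting two coordinates we obtain a simple subalgebra $\fm$ of the
same type which commutes with $H$ and satisfies $H'\in i\fm$. One has
$\dim\fk\leq2\dim\fm$. The quadratic form $Y\mapsto\tr(H^2Y^2)$ is
non--negative on $i\fk$. It is $\fm$--invariant, so on $i\fm$ it equals
$b\langle Y,Y\rangle$ for some $b$. Sum it over an orthonormal basis of $i\fk$
which extends one of $i\fm$. The Casimir operator acts by
$\varepsilon\dim\fk$, whence
\[
b\dim\fm\leq\tr(H^2)\,\varepsilon\dim\fk=2\varepsilon^2\dim\fk .
\]
Thus $\tr(H^2H'^2)=2b\leq8\varepsilon^2$.

(ii) For the finitely many groups of rank at most $8$, formula (\ref{dynkin})
gives $\mu(H)^2\leq2|\lambda|^2\leq C\varepsilon$, which suffices. Let
$\rk K\geq9$. Long roots are conjugate, so we may take $H,H'$ as in (i) inside
a standard subgroup $L$. In types $A$, $B$, $D$ we use $L=SU(4)$ and the roots
$e_1-e_2$, $e_3-e_4$. In type $C$ we use $L$ of type $C_2$ and the roots
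$2e_1$, $2e_2$. By (i) it is enough to prove, for all $L$--modules, that
\begin{equation}\label{local}
\tr(H^4)\leq C\bigl(\tr(H^2H'^2)+\tr(H^2)\bigr).
\end{equation}
We may assume that the module is irreducible, with highest weight $\nu\neq0$
and unit highest vector $v$. Extend $\nu$ by zero on the root spaces. Schur's
lemma gives $\tr A=\int_L(Auv,uv)\,du$ for any operator $A$. Hence, by the
Poincar\'e--Birkhoff--Witt theorem,
\[
\tr(H^2H'^2)=\int_L\nu(\Ad(u)H)^2\,\nu(\Ad(u)H')^2\,du+O(|\nu|^3).
\]
For any real $\nu\neq0$, both factors of the integrand are non--zero real
analytic functions on $L$. So the integral is a positive definite quartic form
in $\nu$. As $\tr(H^4)\leq C|\nu|^4$, inequality (\ref{local}) holds for large
$|\nu|$. Only finitely many $\nu$ remain, and for them $\tr(H^2)>0$.
\end{proof}

\begin{prop}\label{spread}
Let $\lambda=\bigotimes\lambda_v$ be an irreducible module over a product
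$\prod K_v$ of simple groups. Let $H$ be the image of the coroot under a
homomorphism $SU(2)\to\prod K_v$, and put
$x:=\sum_v\varepsilon(\lambda_v)\rk(H|_{V(K_v)})$. Then a random weight $\mu$
of $\lambda$ satisfies
\[
\PP\bigl(\mu(H)^2\geq cx\bigr)\geq c\min(1,x).
\]
\end{prop}

\begin{proof}
We may assume that $x>0$ and that $H$ lies in the Cartan subalgebra. In each
factor where $r_v:=\rk(H|_{V(K_v)})$ is positive, we choose $t_v\geq cr_v$ long
roots which do not vanish on $H$. If $\rk K_v\leq8$, one root suffices.
Otherwise we choose roots involving disjoint sets of coordinates, as follows.
In type $A$ the spectrum of $H$ is symmetric, and we pair its positive
coordinates with its negative ones. In type $C$ we take $2e_i$ for each
non--zero coordinate. In types $B$ and $D$ we form as many disjoint pairs of
non--zero coordinates as possible and take $e_i\pm e_j$ with a suitable sign;
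if there is only one non--zero coordinate, we pair it with any other.

Let $H_1,H_2,\dots$ be the coroots of all the chosen roots. They are mutually
orthogonal. Put $Z:=\sum_i\mu(H_i)^2$, and let $Z_v$ be the part of this sum
which comes from $K_v$. Then $\E Z_v=2t_v\varepsilon(\lambda_v)$, so
$\E Z\geq cx$. Lemma \ref{moments} gives
$\E Z_v^2\leq C(\E Z_v+(\E Z_v)^2)$. The $Z_v$ are independent, so $Z$
satisfies an inequality of the same form. By the Paley--Zygmund inequality,
\begin{equation}\label{PZ}
\PP\bigl(Z\geq\tfrac12\E Z\bigr)\geq\frac{(\E Z)^2}{4\,\E Z^2}
\geq c\min(1,x).
\end{equation}

Write $H=H_0+\sum_{i\geq1}a_iH_i$ with $H_0$ orthogonal to the other $H_i$.
Roots take integer values on $H$, hence $|a_i|\geq1/2$. The law of $\mu$ is
invariant under the reflections in the chosen roots. Therefore $\mu(H)$ has
the same law as $\mu(H_0)+R$, where $R:=\sum_{i\geq1}\pm a_i\mu(H_i)$ with
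independent fair signs. Conditionally on $\mu$, we have $\E R^2\geq Z/4$ and
$\E R^4\leq3(\E R^2)^2$. So $R^2\geq Z/8$ with conditional probability at
least $1/12$. Since $R$ is symmetric, $(\mu(H_0)+R)^2\geq Z/8$ with
conditional probability at least $1/24$. Together with (\ref{PZ}) this proves
the statement.
\end{proof}

For a simple factor $K$ of $G_n$ and $m\leq n$, let $s_m(K)$ be the
codimension of the $G_m$--invariants in $V(K)$. It is non--decreasing in $m$.
For an irreducible module $\lambda=\bigotimes\lambda_v$ of $G_n=\prod K_v$,
put
\[
x_m(\lambda):=\sum_v\varepsilon(\lambda_v)\,s_m(K_v).
\]

\begin{corollary}\label{bound}
We have $w_m(\lambda)\geq c_m\min(1,x_m(\lambda))$. If the characters
$\chi_{\lambda_n}$ converge, then $x_m(\lambda_n)$ is bounded for each $m$.
\end{corollary}

\begin{proof}
Fix a basis of $i\fg_m$ consisting of conjugates of coroots. The sum of the
ranks of its elements on $V(K_v)$ is at least $s_m(K_v)$. So for one element
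$H$ of the basis, the number $x$ in Proposition \ref{spread} is at least
$x_m(\lambda)/\dim G_m$. The first claim follows from
$\PP(\mu(H)\neq0)\leq w_m(\lambda)$. If the characters converge, then for each
$H$ in the basis the laws of $\mu(H)$ converge and are therefore tight. This
gives the second claim.
\end{proof}

\noindent\textbf{Remark.} The characters of $SU(\infty)$ and $Spin(\infty)$
reduce to the published cases. An indecomposable character of $SU(\infty)$ is
a limit of characters $\chi_{\lambda_n}$ of $SU(n)$, with
$\varepsilon(\lambda_n)$ bounded by Corollary \ref{bound}. Extend $\lambda_n$
to $U(n)$ so that the mean of its coordinates lies in $[0,1]$. The second
moments on each $U(m)$ are then bounded, so a subsequence converges to a
character of $U(\infty)$. By (F1), the original character is the restriction
of an indecomposable character of $U(\infty)$. An indecomposable character of
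$Spin(\infty)$ either descends to $SO(\infty)$ or has only spinorial
constituents. Weyl's formula for types $B$ and $C$ shows that multiplication
by $\prod\cos(\theta_i/2)$ on the common torus is an affine bijection from the
characters of $Sp(\infty)$ to the characters of the latter kind.

\section{Characters of small index}

Let $K$ have rank $r\geq9$, and put $V:=V(K)$, $d:=\dim V$, $\tau:=\tau_V$.
For a highest weight $\lambda$ put $k:=\sum|\lambda_i|$. In type $A$ we choose
integer coordinates which minimize this sum. Then
\[
\langle\lambda,2\rho\rangle=\tfrac12\sum_{i,j}|\lambda_i-\lambda_j|\geq dk/2
\]
in type $A$. In the other types the roots $e_i\pm e_j$ give
$\langle\lambda,2\rho\rangle\geq(r-1)k/2$. By (\ref{dynkin}), in all types
\begin{equation}\label{degree}
k\leq5d\,\varepsilon(\lambda).
\end{equation}

Fix $0<\varepsilon_0\leq1/25$ smaller than all non--zero values of
$\varepsilon$ for groups of rank at most $8$. If
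$0<\varepsilon(\lambda)<\varepsilon_0$, then $r\geq9$ and $k<r/2$. In
particular, $\lambda$ is not spinorial. Let $p$ and $-q$ be the sums of its
positive and its negative coordinates, so that $k=p+q$, and $q=0$ outside type
$A$. We call $p,q$ the \emph{degrees} of $\lambda$; the trivial module has
degrees $0,0$. By Weyl's construction, \cite{W}, for $p+q<r/2$ the
constituents of the space of traceless tensors in
$V^{\otimes p}\otimes(V^*)^{\otimes q}$ are exactly the modules whose positive
and negative coordinates have sums $p$ and $-q$.

\begin{prop}\label{monomial}
Let $0<\varepsilon(\lambda)<\varepsilon_0$. Let $g\in K$ be such that $g-1$
has rank at most $s$ on $V$, where $1\leq s\leq d$, and put $y:=ks/d$. Then
\begin{itemize}
\item[\rm(i)] $|1-\chi_\lambda(g)|\leq2y$, and
$\bigl|1-\chi_\lambda(g)-p(1-\tau(g))-q(1-\bar\tau(g))\bigr|\leq Cy^2$;
\item[\rm(ii)] for every $j\geq1$,
\[
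|\chi_\lambda(g)-\tau(g)^p\bar\tau(g)^q|
\leq\frac{2(2y)^j}{j!}+\frac{C_j(1+y)^j}{s}.
\]
\end{itemize}
\end{prop}

\begin{proof}
We may take $g$ in the maximal torus. Fix an orthonormal weight basis of $V$
and the dual basis of $V^*$. Choose a set $\Sigma$ of $s$ indices outside
which the eigenvalues of $g$ equal $1$. Let $P$ be the orthogonal projection
onto a copy of $\lambda$ in the traceless tensors, divided by $\dim\lambda$.
The diagonal entries of $P$ define a random tuple of indices
$(i_1,\dots,i_k)$. If $z_a$ is the eigenvalue of $g$ on the $i_a$th basis
vector of the $a$th tensor factor, then $\chi_\lambda(g)=\E\prod_az_a$.

Let $S\subset\{1,\dots,k\}$ have $j$ elements. The law of $(i_a)_{a\in S}$ is
the diagonal of the partial trace $P_S$ of $P$ over the other factors. The
operator $P_S$ is positive, $K$--invariant, of trace $1$, and supported on
traceless tensors of order $j$. Each constituent of these tensors has a weight
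with $j$ coordinates $\pm1$ and the others $0$. The Weyl orbit of this weight
has at least $\binom rj$ elements. Hence
\[
\|P_S\|\leq\binom rj^{-1}\leq C_jd^{-j},
\]
and every tuple has probability at most $C_jd^{-j}$. For $j=1$ the law is
uniform by Schur's lemma.

Call a $j$--tuple generic if the corresponding weights of $V$ are non--zero
and no two of them are equal or opposite. The Weyl group is transitive on
generic tuples, and there are at most $C_jd^{j-1}$ other tuples. So each
generic tuple has probability $d^{-j}(1+O_j(1/d))$. At most $C_js^{j-1}$
tuples in $\Sigma^j$ are not generic. Consequently, for functions $f_a$
supported on $\Sigma$ with $|f_a|\leq2$,
\begin{equation}\label{indep}
\Bigl|\,\E\prod_{a\in S}f_a(i_a)-\prod_{a\in S}\E f_a(i_a)\Bigr|
\leq C_j\frac{s^{j-1}}{d^j}.
\end{equation}

Expand $\prod_a(1+(z_a-1))$ and group the terms of degree at least $j$ by
their first $j$ factors. This gives
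\begin{equation}\label{taylor}
\Bigl|\prod_az_a-\sum_{|S|<j}\prod_{a\in S}(z_a-1)\Bigr|
\leq\sum_{|S|=j}\prod_{a\in S}|z_a-1|.
\end{equation}
Taking expectations for $j=1$ and $j=2$ proves (i). For (ii), apply
(\ref{taylor}) also to independent uniform indices, for which
$\E\prod_a z_a=\tau(g)^p\bar\tau(g)^q$. By (\ref{indep}), the expectations of
the two truncated sums differ by at most $C_j(1+y)^j/s$. Also by
(\ref{indep}), each right side has expectation at most $(2y)^j/j!+C_jy^j/s$.
\end{proof}

\begin{corollary}\label{approx} $\phantom{x}$
\begin{itemize}
\item[\rm(i)] For each $m$ there is $\delta_m>0$ with the following property.
If $\lambda$ is an irreducible $G_n$--module and $w_m(\lambda)\leq\delta_m$,
then on $G_m$
\[
\Bigl|1-\chi_\lambda-\sum_v\bigl(p_v(1-\tau_v)+q_v(1-\bar\tau_v)\bigr)\Bigr|
\leq C_m\,w_m(\lambda)^2 .
\]
The sum is over the factors with $\varepsilon(\lambda_v)s_m(K_v)>0$, which all
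have rank at least $9$. Here $p_v,q_v$ are the degrees of $\lambda_v$, and
$\tau_v:=\tau_{V(K_v)}$.
\item[\rm(ii)] Let $\lambda_n$ be irreducible modules over simple factors $K_n$
of $G_n$, and put $V_n:=V(K_n)$. Assume that $\chi_{\lambda_n}\to\chi$ and that
$s_m(K_n)\to\infty$ for some $m$. Then the degrees $p_n,q_n$ of $\lambda_n$ are
defined for large $n$, the numbers $(p_n+q_n)s_m(K_n)/\dim V_n$ are bounded for
every $m$, and $\tau_{V_n}^{p_n}\bar\tau_{V_n}^{q_n}\to\chi$.
\end{itemize}
\end{corollary}

\begin{proof}
(i) For small $\delta_m$, Corollary \ref{bound} gives
$x_m(\lambda)\leq w_m(\lambda)/c_m<\varepsilon_0$. The factors omitted from the
sum are trivial on $G_m$. To the others we apply Proposition \ref{monomial}(i)
with $s=s_m(K_v)$; by (\ref{degree}), $\sum y_v\leq5x_m(\lambda)$. It remains
to note that $1-\prod\chi_{\lambda_v}$ differs from $\sum(1-\chi_{\lambda_v})$
by at most $(\sum|1-\chi_{\lambda_v}|)^2$.

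(ii) By Corollary \ref{bound}, $\varepsilon(\lambda_n)s_m(K_n)$ is bounded for
every $m$. So $\varepsilon(\lambda_n)\to0$, and (\ref{degree}) gives the stated
bound. For large $m$ apply Proposition \ref{monomial}(ii) on $G_m$ with
$s=s_m(K_n)$. Let $n\to\infty$, and then let $j\to\infty$.
\end{proof}

\section{Limits of semisimple groups}

We call $\psi\in\cN(G)$ \emph{additive} if
$\int_{G_n}\psi(guhu^{-1})\,du\to\psi(g)+\psi(h)$ for all $g,h\in G$.

\begin{theo}\label{main}
A function $\chi$ on $G$ is an indecomposable character if and only if
\[
\chi=e^{-\psi}\prod_i\varphi_i,
\]
where $\psi$ is additive, the product is finite or countable,
$\sum_i\|1-\varphi_i\|_m<\infty$ for every $m$, and each $\varphi_i$ is of one
of the following types:
\begin{itemize}
\item[\rm(I)] a normalized irreducible character of a compact simple quotient
of $G$, each such quotient being used at most once;
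\item[\rm(II)] an indecomposable character of a finitary quotient of $G$;
\item[\rm(III)] a mixing character which is the limit, along a subsequence, of
the characters $\tau_{V_n}$ of natural $G_n$--modules $V_n$.
\end{itemize}
Every additive function has the form $\lim_n\sum_Va_{n,V}(1-\tau_V)$, where $V$
runs over the natural $G_n$--modules and $a_{n,V}\geq0$.
\end{theo}

The proof rests on three propositions. For $\psi\in\cN(G)$ write
$\psi|_{G_n}=\sum a_n(\lambda)(1-\chi_\lambda)$, and put
\[
\Delta_{m,n}(\psi):=\sum_\lambda a_n(\lambda)\,w_m(\lambda)^2 .
\]
Since $\sum a_n(\lambda)w_m(\lambda)=\|\psi\|_m$ and
$\sum a_n(\lambda)=\|\psi\|_n$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{CS}
\|\psi\|_m^2\leq\|\psi\|_n\,\Delta_{m,n}(\psi).
\end{equation}

\begin{prop}\label{additive}
For $\psi\in\cN(G)$ the following are equivalent:
\begin{itemize}
\item[\rm(a)] $\psi$ is additive;
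\item[\rm(b)] $\lim_n\Delta_{m,n}(\psi)=0$ for every $m$;
\item[\rm(c)] $e^{-\psi}$ is mixing;
\item[\rm(d)] $e^{-\psi}$ is indecomposable.
\end{itemize}
If they hold, then $\psi$ is a limit as in the last sentence of Theorem
{\rm\ref{main}}.
\end{prop}

\begin{proof}
(a)$\Rightarrow$(b). For $g,h\in G_m$ we have
\[
\psi(g)+\psi(h)-\int_{G_n}\psi(guhu^{-1})\,du
=\sum a_n(\lambda)(1-\chi_\lambda(g))(1-\chi_\lambda(h)).
\]
The right side is bounded by $4\|\psi\|_m$, and its integral over
$G_m\times G_m$ is $\Delta_{m,n}(\psi)$. Now use dominated convergence.

(b)$\Rightarrow$(c). In the module $\lambda$, let $Q$ be the projection onto
the orthogonal complement of the $G_m$--invariants. Then
$\tr Q=w:=w_m(\lambda)$ and $\int_{G_n}\tr(QuQu^{-1})\,du=w^2$. The operators
$1-g$ and $1-h$ are supported on $Q$, so by Cauchy--Schwarz
\[
\bigl|\tr\bigl((1-g)u(1-h)u^{-1}\bigr)\bigr|
\leq4w^{1/2}\tr(QuQu^{-1})^{1/2}.
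\]
Integrating over $u$ and summing over $\lambda$, we obtain
\begin{align*}
\int_{G_n}|\psi(guhu^{-1})-\psi(g)-\psi(h)|\,du
&\leq4\sum a_n(\lambda)w_m(\lambda)^{3/2}\\
&\leq4\bigl(\|\psi\|_m\Delta_{m,n}(\psi)\bigr)^{1/2}.
\end{align*}
As $\mathrm{Re}\,\psi\geq0$, this gives (c). Next, (c) implies (d) by (F3).

(d)$\Rightarrow$(a). Let $0<t<1$. Multiplication by the nowhere vanishing
character $e^{-(1-t)\psi}$ turns a non--trivial convex decomposition of
$e^{-t\psi}$ into one of $e^{-\psi}$. So $e^{-t\psi}$ is indecomposable. Apply
(F3) to it and expand to first order in $t$. By (\ref{rank}) the error is
$O(t^2)$ uniformly in $n$. Dividing by $t$ and letting $t\to0$ gives (a).

Finally, assume (b) and fix $m$. The terms of $\psi|_{G_n}$ with
$w_m(\lambda)>\delta_m$ contribute at most $2\Delta_{m,n}(\psi)/\delta_m$ on
$G_m$. By Corollary \ref{approx}(i), the sum of the other terms is within
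$C_m\Delta_{m,n}(\psi)$ of a non--negative combination of the $1-\tau_V$. Its
coefficients are finite, because the degrees are bounded by $\rk G_n$. Letting
$m$ grow slowly with $n$ proves the last claim.
\end{proof}

\begin{prop}\label{primes}
Every prime character is of type {\rm(I)}, {\rm(II)}, or {\rm(III)}.
\end{prop}

\begin{proof}
Let $\varphi$ be prime, and consider any sequence with
$\chi_{\lambda_n}\to\varphi$. Write $\chi_{\lambda_n}$ as a product over the
simple factors of $G_n$. By Lemma \ref{array}(iii), each subsequence has a
further subsequence along which
\begin{equation}\label{onefactor}
\chi_{\lambda_n}=\chi_{\nu_n}\sigma_n,\qquad
\chi_{\nu_n}\to\varphi,\qquad\sigma_n\to1,
\end{equation}
where $\nu_n$ is an irreducible module over a simple factor $K_n$ of $G_n$.

Assume first that, for some such choice, $s_m(K_n)$ is bounded in $n$ for
every $m$. The group $G_m$ has finitely many modules of each dimension. After a
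diagonal argument, the non--trivial part of $V(K_n)|_{G_m}$ is therefore a
fixed module $W_m$ for large $n$. Then $W_{m+1}$ restricts to the sum of $W_m$
and a trivial module. A simple factor of $G_m$ which acts trivially on $W_m$
maps trivially to $K_n$ for large $n$, so $\varphi$ equals $1$ on it. Thus
$\varphi$ descends to a quotient of $G$ to which Theorem \ref{DP} applies. By
(F3), an indecomposable character of a restricted direct product is a product
of indecomposable characters of the factors. As $\varphi$ is prime, it is of
type (I) or (II).

In the remaining case we can always refine (\ref{onefactor}) so that
$s_m(K_n)\to\infty$ for some $m$. By Corollary \ref{approx}(ii), $\varphi$ is
then a limit of products of natural characters. By Lemma \ref{array}(iii) it is
a limit of natural characters. Moreover, $\rk K_n\to\infty$. Applying
(\ref{variance}) to $\chi_{\nu_n}$ and (\ref{rank}) to $1-\sigma_n$, we get
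\[
\int_{G_n}|\chi_{\lambda_n}(guhu^{-1})-\varphi(g)\varphi(h)|\,du\to0 .
\]
This holds along a subsequence of every subsequence, hence along the whole
sequence. Apply it to the random sequence of (F2) and take expectations. We
conclude that $\varphi$ is mixing.
\end{proof}

\begin{prop}\label{khinchin}
Every indecomposable character $\chi$ equals $e^{-\psi}\prod_i\varphi_i$, where
$\psi$ is additive, the $\varphi_i$ are prime, and
$\sum_i\|1-\varphi_i\|_m<\infty$ for every $m$.
\end{prop}

\begin{proof}
Call $\sigma$ a divisor of $\chi$ if $\chi=\sigma\sigma'$ for characters
$\sigma,\sigma'$. The divisors form a compact set by Lemma \ref{array}(i).
Choose neighbourhoods $U_m$ of $1$ in $G_m$ on which $|\chi|\geq1/2$, and put
\[
D(\sigma):=-\sum_m2^{-m}\int_{U_m}\log|\sigma(g)|\,dg .
\]
On the set of divisors $D$ is continuous, turns products into sums, and is
positive except at $\sigma=1$.

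If an indecomposable divisor $\eta$ equals $\sigma\sigma'$, then either factor
can be replaced by an indecomposable one with the same value of $D$. Indeed,
decompose $\sigma$ as in (F1). Almost every component $\sigma_1$ satisfies
$\sigma_1\sigma'=\eta$, and then $D(\sigma_1)=D(\sigma)$.

Put $\eta_0:=\chi$. As long as $\eta_N$ has prime divisors, choose one of them,
$\varphi_{N+1}$, for which $D$ is at least half of its supremum over these
divisors. Write $\eta_N=\varphi_{N+1}\eta_{N+1}$ with $\eta_{N+1}$
indecomposable. If the process stops, let $\eta$ be the last $\eta_N$.
Otherwise $\sum_i\|1-\varphi_i\|_m<\infty$ by Lemma \ref{array}(i), and a limit
point $\eta$ of the $\eta_N$ satisfies $\eta_N=\eta\prod_{i>N}\varphi_i$ for
all $N$. Almost every component of $\eta$ satisfies the same equations, and
hence equals $\lim\eta_N=\eta$. So $\eta$ is indecomposable. It has no prime
divisor, since such a divisor would divide every $\eta_N$, whereas
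$D(\varphi_N)\to0$.

We claim that any indecomposable divisor of $\eta$ is a product
$\sigma\sigma'$ of indecomposable characters with $D(\sigma)=D(\sigma')$. By
compactness, choose a factorization for which $|D(\sigma)-D(\sigma')|$ is
minimal, and make both factors indecomposable. Suppose $D(\sigma)>D(\sigma')$.
As $\sigma$ has no prime divisor, repeated splitting produces a non--trivial
divisor of $\sigma$ with arbitrarily small $D$. Moving it to $\sigma'$
contradicts minimality, which proves the claim.

Thus, for every $n$, $\eta$ is a product of $2^n$ characters on which $D$
equals $2^{-n}D(\eta)$. Apply Lemma \ref{array}(ii) to these families. All the
limits $\sigma_j$ have $D(\sigma_j)=0$, so $\eta=e^{-\psi}$. By Proposition
\ref{additive}, $\psi$ is additive.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{main}.}
Let $\chi$ be indecomposable. In view of the three propositions, we only need
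to check that two non--trivial factors $\chi_\lambda,\chi_{\lambda'}$ cannot
come from the same compact simple quotient. Suppose
$\chi=\chi_\lambda\chi_{\lambda'}\sigma$. The module $\lambda\otimes\lambda'$
has two non--isomorphic constituents $\nu,\nu'$, and indecomposability gives
$\chi_\nu\sigma=\chi=\chi_{\nu'}\sigma$. So the analytic functions $\chi_\nu$
and $\chi_{\nu'}$ agree near the identity, which is impossible.

Conversely, consider a product as in the statement. Characters of type (II)
are mixing by (\ref{variance}), (F2), and the last sentence of Theorem
\ref{DP}. Hence each finite partial product, with $e^{-\psi}$ included, is a
mixing character times a normalized character which is irreducible on $G_n$
for large $n$. Such a product satisfies the condition of (F3). By
(\ref{rank}), the remaining factors change the value at $guhu^{-1}$ by at most
$4\sum_{i>N}\|1-\varphi_i\|_m$, uniformly in $u$, when $g,h\in G_m$. So the
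full product satisfies (F3) too. \hfill$\Box$

\medskip

Allowing the groups to have central tori changes little.

\begin{prop}\label{tori}
Let $\Gamma$ be the union of a chain of compact connected Lie groups
$\Gamma_n$, and let $\chi$ be an indecomposable character of $\Gamma$. Its
restriction to the commutator subgroup $\Gamma'$ is indecomposable, and
determines $\chi$ up to a one--dimensional character.
\end{prop}

\begin{proof}
Let $\pi$ be the representation attached to $\chi$. It generates a finite
factor $M$. The $\Gamma_n$--averages of an element of $M$ converge strongly to
its trace, so
\[
\int_{\Gamma_n}\pi(gug^{-1}u^{-1})\,du\to\chi(g^{-1})\pi(g).
\]
The elements with $\chi(g)\neq0$ generate $\Gamma$. Hence $\pi(\Gamma')$
generates $M$, and the restriction is indecomposable. Two characters with the
same restriction thus give representations $\pi_1,\pi_2$ in the same factor
which agree on $\Gamma'$. Then $\pi_1(g)^{-1}\pi_2(g)$ commutes with
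$\pi_1(\Gamma')$, and so is a scalar.
\end{proof}

\noindent\textbf{Example 1.} Let $A$ be the union of any chain of
finite--dimensional $C^*$--algebras $A_n$ without one--dimensional summands.
The inclusions need not be unital. Let $G_n$ be the product of the special
unitary groups of the summands of $A_n$, viewed inside the unitization $A^+$.
By compactness, a character of type (III) equals $t(g)$ or $t(g^{-1})$ for a
tracial state $t$ of $A^+$, which can be taken extreme. An additive function
is a limit of functions $T_n(1-g)+T_n'(1-g^{-1})$, with $T_n,T'_n$ positive
traces on $A_n$. The mean of such a function over $G_m$ is the value of
$T_n+T_n'$ at the unit of $A_m$, so the traces converge along a subsequence.
Therefore every indecomposable character of $G$ is a product of characters of
types (I) and (II) and of a function
\[
\prod_it_i(g)\prod_jt_j'(g^{-1})\;\exp\bigl(T(g-1)+T'(g^{-1}-1)\bigr),
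\]
where $T,T'$ are positive traces on $A$. For unital inclusions the two
products are finite, and $T=T'=0$ by (\ref{CS}). For simple unital $A$ such
products of traces are the characters found in \cite{EI}, up to
one--dimensional factors.

\section{Limits of simple groups}

In this section all $G_n$ are simple. Let $I_n$ be the index of $G_1\to G_n$.
If $I_n$ is bounded, then almost all maps $G_n\to G_{n+1}$ have index $1$, and
$G$ is compact or finitary by \cite[Corollary 2.4]{DP}. We therefore assume
that $I_n\to\infty$. Put
\[
V_n:=V(G_n),\quad d_n:=\dim V_n,\quad s_n:=s_1(G_n),\quad
\psi_n:=\frac{d_n}{s_n}(1-\tau_n),
\]
where $\tau_n$ is the normalized character of $V_n$. Then $\|\psi_n\|_1=1$.
Also $s_n\to\infty$, since $G_1$--modules of bounded dimension have bounded
index.

We call the chain \emph{tight} if for each $\delta>0$ there is $N$ such that,
for all $n$, the irreducible $G_1$--constituents of $V_n$ of dimension greater
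than $N$ have total dimension at most $\delta s_n$. Equivalently, the sequence
$\psi_n|_{G_1}$ is relatively compact. By (\ref{dynkin}) and additivity of the
index, the condition $I_n=O(s_n)$ is sufficient for tightness.

\begin{theo}\label{simple}
After replacing some of the $V_n$ by their duals, exactly one of the following
statements holds.
\begin{itemize}
\item[\rm(i)] The chain is not tight, and $1$ is the only character of $G$.
\item[\rm(ii)] The chain is tight, $s_n/d_n$ has a positive limit, and $\tau_n$
converges to a character $\tau$. The indecomposable characters of $G$ are the
functions $\tau^p\bar\tau^q$ with integers $p,q\geq0$.
\item[\rm(iii)] The chain is tight, $s_n/d_n\to0$, and $\psi_n$ converges to a
function $\psi$. The indecomposable characters of $G$ are the functions
$\exp(-a\psi-b\bar\psi)$ with real $a,b\geq0$.
\end{itemize}
\end{theo}

\begin{proof}
By (F2) and Corollary \ref{approx}(ii), every indecomposable character has the
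form
\begin{equation}\label{limit}
\chi=\lim\tau_n^{p_n}\bar\tau_n^{q_n},\qquad
\text{with } y_n:=(p_n+q_n)s_n/d_n \text{ bounded}.
\end{equation}
By (F2) and (\ref{variance}) it is mixing.

We show first that a non--trivial character exists if and only if the chain is
tight. If one exists, then by (F1) there is $\chi\neq1$ as in (\ref{limit}). It
is non--trivial on $G_1$, because the conjugates of $G_1$ generate $G$. On
$G_1$ we have $|1-\tau_n^{p_n}\bar\tau_n^{q_n}|\leq2y_n$, so
$\liminf y_n>0$. By Lemma \ref{array}(i), the functions
$y_n\mathrm{Re}\,\psi_n$ are relatively compact. Hence so are the
$\mathrm{Re}\,\psi_n$. Dual modules have equal dimensions, so the chain is
tight.

Conversely, let the chain be tight and fix $m$. The algebra $\fg_m$ is spanned
by at most $\dim G_m$ conjugates of $\fg_1$, so $\|\psi_n\|_m\leq\dim G_m$. Let
$H$ be a coroot of $G_1$ and let $N\geq1$. By Proposition \ref{spread}, in an
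irreducible $G_m$--module with $\varepsilon\geq N$ a proportion at least $c$ of
the eigenvalues of $H$ have square at least $cN$. By tightness, the number of
such eigenvalues in $V_n$, divided by $s_n$, tends to $0$ as $N\to\infty$,
uniformly in $n$. The same therefore holds for the total dimension of the
$G_m$--constituents of $V_n$ with $\varepsilon\geq N$. So $\psi_n|_{G_m}$ is
relatively compact for every $m$. Any limit point $\psi'$ of the sequence
$\psi_n$ gives a non--trivial character $e^{-\psi'}$.

From now on the chain is tight. Suppose that $G$ has a prime character $\tau$.
Apply Lemma \ref{array}(iii) to (\ref{limit}) along an arbitrary subsequence.
It shows that $\tau_n\to\tau$, once suitable $V_n$ are replaced by their duals.
Then $s_n/d_n=\|1-\tau_n\|_1\to\|1-\tau\|_1>0$. So for any $\chi$ the exponents
in (\ref{limit}) are bounded, and $\chi=\tau^p\bar\tau^q$. All these products
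are mixing, and we are in case (ii).

Suppose that $G$ has no prime character. By Propositions \ref{additive} and
\ref{khinchin}, the indecomposable characters are the $e^{-f}$ with $f$ in the
cone $\Psi$ of additive functions. In particular $\Psi\neq0$. By Proposition
\ref{additive}, each $f\in\Psi$ has the form
\begin{equation}\label{cone}
f=\lim(a_n\psi_n+b_n\bar\psi_n),\qquad a_n,b_n\geq0,\qquad
a_n+b_n\to\|f\|_1 .
\end{equation}
Take $f\in\Psi$ with $\|f\|_1=1$, and let $\psi'$ be any limit point of the
$\psi_n$. Then $\psi'+\bar\psi'=f+\bar f$. The quantity $\Delta_{m,n}$ is linear
and invariant under complex conjugation, so
$\Delta_{m,n}(\psi')=\Delta_{m,n}(f)$. Hence $\psi'$ and $\bar\psi'$ lie in
$\Psi$, and by (\ref{cone}) they generate this cone. They are thus the
endpoints of the possibly degenerate segment $\{f\in\Psi:\|f\|_1=1\}$, and the
pair $\{\psi',\bar\psi'\}$ does not depend on the limit point. After replacing
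suitable $V_n$ by their duals, $\psi_n$ converges to a function $\psi$, and
$\Psi=\{a\psi+b\bar\psi:a,b\geq0\}$.

It remains to see that $s_n/d_n\to0$. If a subsequence had a limit $\delta>0$,
then $1-\delta\psi$ would be a limit of characters $\tau_n$. This would give
$\|\psi\|_n\leq1/\delta$ for all $n$. By (\ref{CS}) we would have
$\Delta_{1,n}(\psi)\geq\delta$, contrary to additivity. So we are in case
(iii).
\end{proof}

\begin{corollary}
Assume that $V_{n+1}$ is irreducible over $G_n$ and that $d_{n+1}>d_n$ for all
$n$. Then $1$ is the only character of $G$.
\end{corollary}

\begin{proof}
None of the embeddings is standard, so $I_n\to\infty$ by
\cite[Corollary 2.4]{DP}. We have $\tau_{n+1}|_{G_n}=\chi_{\lambda_n}$, where
$\lambda_n$ is neither trivial nor natural. So $k_n:=p_n+q_n\geq2$ whenever the
degrees of $\lambda_n$ are defined. In case (ii) of Theorem \ref{simple},
Corollary \ref{approx}(ii) would give $|\tau|\leq|\tau|^2$. This is impossible,
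as $\tau$ is continuous and non--trivial. In case (iii) put $u_n:=s_n/d_n$.
Integrating Corollary \ref{approx}(i) over $G_1$ would give
$u_{n+1}=k_nu_n+O(u_{n+1}^2)$, which contradicts $u_n\to0$.
\end{proof}

We conclude with a family of non--diagonal chains in which the existence of
characters depends on the proportion of trivial summands.

\medskip

\noindent\textbf{Example 2.} Fix positive integers $l$ and $t$. Let
$G_n=SU(V_n)$, where $V_1=\mathbb{C}^2$ and $V_{n+1}$ is the sum of $l$ copies
of $V_n\otimes V_n$ and a trivial module of dimension $td_n^2$. Then
$\tau_{n+1}=F(\tau_n)$ on $G_n$, where
\[
F(z):=\frac{lz^2+t}{l+t},\qquad
\theta:=F'(1)=\frac{2l}{l+t}=\frac{I_{n+1}/d_{n+1}}{I_n/d_n}.
\]
Thus $F$ is the generating function of a Galton--Watson process, whose mean
$\theta$ is the growth rate of the index per unit of dimension. Write $F^j$
for the iterates of $F$.

Let $l<t$, so that $\theta<1$. Since $1-F(z)=\theta(1-z)(1+z)/2$, the limit
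\[
\kappa(z):=\lim_j\frac{1-F^j(z)}{\theta^j}
=(1-z)\prod_{j\geq0}\frac{1+F^j(z)}2
\]
exists uniformly on the closed unit disc, and it is not identically zero on
$[-1,1]$. Hence we are in case (iii). The indecomposable characters of $G$ are
given on $G_m$ by
\[
\exp\bigl(-\theta^{-m}(a\,\kappa(\tau_m)+b\,\kappa(\bar\tau_m))\bigr),
\qquad a,b\geq0 .
\]

Let $l\geq t$ and $-1<z<1$. If $l>t$, then $F^j(z)\to t/l$. If $l=t$, then
$j(1-F^j(z))\to2$. In both cases any limit of the $\psi_n$ is constant on the
non--central elements of $G_1=SU(2)$. A continuous such function which
vanishes at the identity is zero, whereas $\|\psi_n\|_1=1$. So the chain is not
tight, and $G$ has no non--trivial character.

\end{document}
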